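\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\K}{\mathcal{K}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Limits of Transference]{The Limits of Transference For Spherical Harmonic and Eigenfunction Expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By de Leeuw's theorem, a continuous radial Fourier multiplier of $L^p(\RR^d)$ gives uniformly bounded spectral multipliers on a flat torus. Denson proved the same on the sphere $S^d$ for compactly supported symbols, when $1/(d-1) < |1/p - 1/2| < 1/2$. We show that on $S^d$ this transference principle fails by a power of the frequency whenever $0 < |1/p - 1/2| < 1/2d$. The threshold is sharp: beyond it, no power is lost. We then show that in dimensions $d \geq 3$, de Leeuw's theorem characterizes flat manifolds among all compact Riemannian manifolds. The main new tool is an extension theorem, which interpolates arbitrary values on concentric spheres by a radial multiplier of small norm. Its proof combines local smoothing with refined decoupling, applied at a scale found by pigeonholing.
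\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected manifold of dimension $d \geq 2$, without boundary and equipped with a smooth volume density. Let $P \geq 0$ be a classical, elliptic, self-adjoint pseudodifferential operator of order one on $M$. The main examples are $P = \sqrt{-\Delta}$ on a Riemannian manifold, and the \emph{degree operator} on $S^d$, which multiplies a spherical harmonic of degree $k$ by $k$. A bounded continuous function $m: [0,\infty) \to \CC$ defines spectral multipliers $m(P/R)$ on $M$. It also defines a radial Fourier multiplier $m(|D|)$ on $\RR^d$, whose $L^p$ operator norm we denote by $\| m \|_{M^p}$. A \emph{transference principle} is an inequality
\begin{equation} \label{transference}
    \sup\nolimits_{R > 0} \| m(P/R) \|_{L^p(M) \to L^p(M)} \lesssim \| m \|_{M^p}.
\end{equation}
On a flat torus, \eqref{transference} holds for all $p$ by de Leeuw's theorem \cite{deLeeuw}. Denson \cite{Denson} proved it on $S^d$, for symbols supported in a fixed compact subset of $(0,\infty)$, when $1/(d-1) < |1/p - 1/2| < 1/2$. This raises two questions: how far does the range of exponents extend, and on which manifolds does \eqref{transference} hold for every $p$? We answer the first up to endpoints and $R^\varepsilon$ losses, and the second in all dimensions $d \geq 3$.

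\subsection{Statement of Main Results}

Write
\begin{equation}
    \theta(p) = |1/p - 1/2| \quad\text{and}\quad \alpha(p) = (d-1)\, \theta(p),
\end{equation}
and define the \emph{transference constant at frequency $R$} by
\begin{equation}
    \K_p(P,R) = \sup \big\{ \| m(P/R) \|_{L^p(M) \to L^p(M)} : m \in C_c^\infty(1/4,8),\ \| m \|_{M^p} \leq 1 \big\}.
\end{equation}
If \eqref{transference} holds, then $\K_p(P,R)$ is bounded in $R$.

\begin{theorem} \label{sphereTheorem}
    Let $P$ be the degree operator on $S^d$, $d \geq 2$. Let $1 < p < \infty$ and $\varepsilon > 0$. Then the following hold for all large $R$.
    \begin{enumerate}
        \item[(a)] If $\theta(p) > 1/2d$, then $\K_p(P,R) \lesssim R^\varepsilon$.
        \item[(b)] If $0 < \theta(p) < 1/2d$, then
        \begin{equation} \label{sphereBounds}
            R^{\alpha(p)/2 - \varepsilon} \lesssim \K_p(P,R) \lesssim R^{\alpha(p) + \varepsilon}.
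        \end{equation}
    \end{enumerate}
\end{theorem}

Thus the growth exponent of the transference constant jumps from $0$ to at least $(d-1)/4d$ as $p$ crosses $2d/(d+1)$. The main assertion is the lower bound in \eqref{sphereBounds}. It uses only the gaps in the spectrum, and so it holds more generally.

\begin{theorem} \label{gapTheorem}
    Suppose that
    \begin{enumerate}
        \item the unit cospheres of the principal symbol of $P$ have non-vanishing Gaussian curvature, and
        \item distinct eigenvalues of $P$ differ by at least some fixed positive number.
    \end{enumerate}
    If $0 < \theta(p) < 1/2d$ and $\varepsilon > 0$, then $\K_p(P,R) \gtrsim R^{\alpha(p)/2 - \varepsilon}$ for all large $R$.
\end{theorem}

These hypotheses are satisfied by the operators studied in \cite{Denson}, whose eigenvalues lie in an arithmetic progression. They are also satisfied by $\sqrt{-\Delta}$ on the compact rank one symmetric spaces and their quotients. Positive constant curvature is the one non-flat geometry that examples built from wave packets do not rule out, and Theorem \ref{gapTheorem} therefore leads to a classification.

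\begin{theorem} \label{rigidityTheorem}
    Let $M$ be a compact connected Riemannian manifold of dimension $d \geq 3$, and let $P = \sqrt{-\Delta}$. The following are equivalent.
    \begin{enumerate}
        \item[(i)] $M$ is flat.
        \item[(ii)] The transference principle \eqref{transference} holds for every $1 < p < \infty$.
        \item[(iii)] $\K_p(P,R)$ is bounded in $R$ for one $p$ with $1/(2d+2) < \theta(p) < 1/2d$.
    \end{enumerate}
    Moreover, if $M$ is not flat and $p$ is as in (iii), then $\K_p(P,R) \geq R^c$ for some $c > 0$ and all large $R$.
\end{theorem}

Behind these results is a theorem about radial multipliers on $\RR^d$.

\begin{theorem} \label{extensionTheorem}
    Let $d \geq 2$, $0 < \theta(p) < 1/2d$ and $\varepsilon > 0$. Let $N \geq 2$, let $\Lambda \subset [1/2,4]$ be a $1/N$-separated set with $L$ elements, and let $|a_\nu| \leq 1$ for $\nu \in \Lambda$. Then there is $m \in C_c^\infty(1/4,8)$ with $m(\nu) = a_\nu$ for all $\nu \in \Lambda$, and
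    \begin{equation} \label{extensionBound}
        \| m \|_{M^p} \lesssim_{d,p,\varepsilon} N^\varepsilon L^{\frac{d+1}{2} \theta(p)}.
    \end{equation}
\end{theorem}

For comparison, multiplying the spherical harmonics of $L$ consecutive degrees $k \sim L$ by random signs produces an operator of norm about $L^{d \theta(p)}$ on $L^p(S^d)$. Transference fails because $(d+1)/2 < d$.

\begin{remark}
    We use the Euclidean local smoothing theorem, stated as Theorem \ref{localSmoothing} below. It is due to Guth, Wang and Zhang \cite{GWZ} for $d = 2$. For $d \geq 3$ it is the main result of the recent preprint \cite{OpenAI}; see also \cite{WangNotes}. We do not settle the endpoint $\theta(p) = 1/2d$, the exact exponent in \eqref{sphereBounds}, or the analogue of Theorem \ref{rigidityTheorem} for surfaces of variable curvature.
\end{remark}

\subsection{Applications to Eigenfunction Expansions}

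On each of these spaces there is a summation method which works for Fourier integrals but not for eigenfunction expansions.

\begin{corollary}
    Let $P$ and $p$ be as in Theorem \ref{gapTheorem}, or as in the last sentence of Theorem \ref{rigidityTheorem}. Then there is a continuous, compactly supported function $m$, equal to one near the origin, such that
    \begin{equation}
        \lim\nolimits_{R \to \infty} \| m(|D|/R) f - f \|_{L^p(\RR^d)} = 0 \quad\text{for all $f \in L^p(\RR^d)$},
    \end{equation}
    while $\limsup_{R \to \infty} \| m(P/R) f \|_{L^p(M)} = \infty$ for some $f \in L^p(M)$.
\end{corollary}
\begin{proof}
    Let $Y$ be the closure of $C_c^\infty(1/4,8)$ in the norm $\| \cdot \|_{M^p}$. This norm dominates the supremum norm, so $Y$ is a Banach space of continuous functions. The map $m \mapsto m(P/R)$ has norm $\K_p(P,R)$ on $Y$. By the Banach--Steinhaus theorem, there is $m_1 \in Y$ for which the norms of $m_1(P/R)$ are unbounded as $R \to \infty$.

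    Let $m_0$ be smooth, compactly supported, and equal to one near the origin. The operators $m_0(P/R)$ are uniformly bounded on $L^p(M)$. Set $m = m_0 + m_1$. A second application of Banach--Steinhaus gives the function $f \in L^p(M)$. Convergence on $\RR^d$ holds because $\| m \|_{M^p} < \infty$ and functions with compactly supported Fourier transform are dense.
\end{proof}

\subsection{Related Results}

Transference in the direction opposite to \eqref{transference} holds for every $p$. This is due to Bonami and Clerc \cite{BonamiClerc} on spheres, and to Mitjagin \cite{Mitjagin} on general manifolds. Other forms of transference to compact groups and symmetric spaces are studied in \cite{Strichartz,Weiss,Dooley,GuptaHare}. In particular, Weiss \cite{Weiss} transferred multipliers from radial functions on $\RR^3$ to central functions on $SU(2) = S^3$ when $1 \leq p < 3/2$. This is the threshold of Theorem \ref{sphereTheorem} for $d = 3$.

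The positive results of \cite{Denson} pass through a size condition on the Fourier transform of the symbol. Extend $m$ evenly, write $m(\lambda) = \int \widehat{m}(t) e^{it\lambda}\, dt$, and let
\begin{equation}
    C_p(m) = \big\| \langle t \rangle^{\alpha(p)} \widehat{m} \big\|_{L^p(\RR)}.
\end{equation}
Garrig\'os and Seeger \cite{GarrigosSeeger} showed that for $m$ supported in $[1/4,8]$,
\begin{equation} \label{GSInequality}
    C_p(m) \lesssim \| m \|_{M^p} \quad\text{if $1 < p < 2d/(d+1)$}.
\end{equation}
For $1 < p < 2(d-1)/(d+1)$, Heo, Nazarov and Seeger \cite{HNS} proved the converse, and Denson proved that $C_p(m)$ controls the operators $m(P/R)$ on the sphere. For $p \geq 2d/(d+1)$, finiteness of $C_p(m)$ does not even make $m$ bounded, so this route is closed. Theorem \ref{sphereTheorem} shows that past this exponent the conclusion itself is false.

C. Zhang \cite{Zhang} recently derived the full Euclidean range of Bochner--Riesz estimates on $S^d$ from Euclidean local smoothing, by means of the Penrose transform. So Bochner--Riesz means do not detect the power loss in \eqref{sphereBounds}. The two upper bounds in Theorem \ref{sphereTheorem} combine this use of the Penrose transform with the periodization argument of \cite{Denson}, and we include them to show that the threshold is sharp.

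Zhang also showed that the Euclidean Bochner--Riesz estimates fail on compact hyperbolic manifolds, and Proposition \ref{hyperbolicProp} is a version of his example. That variable curvature can compress geodesic tubes was discovered by Minicozzi and Sogge \cite{MinicozziSogge,SoggeNikodym}. Dai, Gong, Guo and Zhang \cite{DGGZ} used Jacobi fields to show that the distance function satisfies Bourgain's condition only in constant curvature. Proposition \ref{variableProp} is a direct, quantitative implementation of that mechanism. The new ingredient in Theorem \ref{rigidityTheorem} is the treatment of positive constant curvature.

\subsection{Summary of Proof}

The operator $m(P/R)$ sees only the values of $m$ on the rescaled spectrum. If the spectrum has gaps, we may concentrate $m$ on extremely short intervals around these values. The proof has three parts.
\begin{itemize}
    \item[(A)] In Section \ref{annuliSection} we prove Theorem \ref{extensionTheorem} by estimating the $L^2$ norm of $m(|D|) f$ on an arbitrary set $E$. Refined decoupling gives a gain if $E$ has low density at a scale $r$. Local smoothing gives a gain if the $r^2$-neighborhood of $E$ is small. When the annuli are thin enough, there is room to find a scale at which the density of $E$ barely drops between $r$ and $r^2$, and there both gains can be used at once.

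    \item[(B)] In Section \ref{signsSection} we show that multiplying the eigenspaces of $P$ by suitable signs spreads a point mass over a fixed proportion of $M$. Together with (A), this proves Theorem \ref{gapTheorem}.

    \item[(C)] In Section \ref{packetSection} we use wave packets to rule out negative and variable curvature, which proves Theorem \ref{rigidityTheorem}.
\end{itemize}
Section \ref{upperSection} contains the upper bounds of Theorem \ref{sphereTheorem}. Two routine calculations are deferred to the appendix.

\section{Preliminary Setup}

By duality, $\| m \|_{M^p} = \| m \|_{M^{p'}}$ and $\K_p = \K_{p'}$. So we may assume $1 < p < 2$. We write $q = p'$, $\theta = \theta(p)$, $\alpha = \alpha(p)$, and
\begin{equation}
    q_d = 2d/(d-1), \quad\text{so that}\quad \theta(q_d) = 1/2d.
\end{equation}
Implicit constants may depend on $d$, $p$, $M$, $P$ and $\varepsilon$. The letter $\varepsilon$ denotes an arbitrarily small positive number, which may change from line to line. We fix two non-negative cutoffs: $\psi \in C_c^\infty(1/2,4)$, equal to one on $[3/4,2]$, and $\beta \in C_c^\infty(0,\infty)$, equal to one on $[1/4,8]$.

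We use two deep results about Euclidean space. The first is local smoothing. It is usually stated on the time interval $[1,2]$, and the form below follows by rescaling and summing over dyadic time intervals.

\begin{theorem}[\cite{GWZ,OpenAI}] \label{localSmoothing}
    Let $2 \leq q < \infty$ and $s(q) = \max(0, \alpha(q) - 1/q)$. For any $\zeta \in C_c^\infty(0,\infty)$ and all $\lambda, \tau > 0$,
    \begin{equation}
        \left( \fint_{|t| \leq \tau} \big\| e^{it|D|} \zeta(|D|/\lambda) f \big\|_{L^q(\RR^d)}^q\, dt \right)^{1/q} \lesssim (1 + \lambda \tau)^{s(q) + \varepsilon} \| f \|_{L^q(\RR^d)}.
    \end{equation}
\end{theorem}

Note that $s(q) = 0$ exactly when $q \leq q_d$. The second result is a weighted extension estimate of Carbery, Iliopoulou and Wang, derived from the refined decoupling inequality of \cite{GIOW}.

\begin{theorem}[{\cite[Theorem 1.2]{CIW}}] \label{CIWTheorem}
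    Let $B \subset \RR^d$ be a ball of radius $\varrho \geq 1$. For $g \in L^2(S^{d-1})$ and $w \geq 0$,
    \begin{equation}
        \int_B |\widehat{g\, d\sigma}|^2 w \lesssim \varrho^\varepsilon \sup_{\mathcal{T}} \left( \int_{\mathcal{T}} w^{\frac{d+1}{2}} \right)^{\frac{2}{d+1}} \| g \|_{L^2(S^{d-1})}^2,
    \end{equation}
    where $\mathcal{T}$ ranges over tubes of length $\varrho$ and radius $\varrho^{1/2}$.
\end{theorem}

For a power of two $r$, an \emph{$r$-cube} is a dyadic cube of side length $r$. We say that a measurable set $E$ has \emph{density at most $\delta$ at scale $r$} if $|E \cap Q| \leq \delta |Q|$ for every $r$-cube $Q$. We need Theorem \ref{CIWTheorem} only in the following form.

\begin{lemma} \label{densityLemma}
    Let $r \geq 2$. Suppose $E$ lies in an $r^2$-cube and has density at most $\delta$ at scale $r$. If $\nu \in [1/2,4]$ and $\widehat{g}$ is supported in $\{ \xi : | |\xi| - \nu | \leq r^{-2} \}$, then
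    \begin{equation}
        \int_E |g|^2 \lesssim r^\varepsilon \delta^{\frac{2}{d+1}} \| g \|_{L^2(\RR^d)}^2.
    \end{equation}
\end{lemma}
\begin{proof}
    Let $g_s(x) = \int_{S^{d-1}} \widehat{g}(s\omega) e^{is x \cdot \omega}\, d\sigma(\omega)$. A tube of length $O(r^2)$ and radius $O(r)$ meets $O(r)$ of the $r$-cubes, so it meets $E$ in measure $O(\delta r^{d+1})$. For $|s - \nu| \leq r^{-2}$, Theorem \ref{CIWTheorem} therefore gives, after a dilation by a factor comparable to one,
    \begin{equation}
        \int_E |g_s|^2 \lesssim r^{2 + \varepsilon} \delta^{\frac{2}{d+1}} \int_{S^{d-1}} |\widehat{g}(s\omega)|^2\, d\sigma(\omega).
    \end{equation}
    By polar coordinates and Cauchy--Schwarz, $|g|^2 \lesssim r^{-2} \int_{|s - \nu| \leq r^{-2}} |g_s|^2\, ds$. Now integrate over $E$ and apply Plancherel's theorem.
\end{proof}

\section{Analysis of Thin Annuli via Density Methods} \label{annuliSection}

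In this section we prove Theorem \ref{extensionTheorem}. Note that $L \leq 4N$. Fix $\chi \in C_c^\infty(-1/10,1/10)$ with $\chi(0) = 1$. For a parameter $T \geq N$ to be chosen, set
\begin{equation} \label{mDefinition}
    m(\lambda) = \sum\nolimits_{\nu \in \Lambda} a_\nu\, \chi \big( T(\lambda - \nu) \big).
\end{equation}
Then $m \in C_c^\infty(1/4,8)$ and $m(\nu) = a_\nu$. Define
\begin{equation}
    A = m(|D|), \qquad A_\nu = \chi \big( T(|D| - \nu) \big), \qquad Gf = \Big( \sum\nolimits_\nu |A_\nu f|^2 \Big)^{1/2}.
\end{equation}

\subsection{Estimates at a Single Scale}

The first lemma is the usual passage from local smoothing to a square function estimate; compare \cite{KanekoSunouchi}.

\begin{lemma} \label{squareLemma}
    For $2 \leq q \leq q_d$, we have $\| Gf \|_{L^q} \lesssim T^\varepsilon \| f \|_{L^q}$.
\end{lemma}
\begin{proof}
    Write $\chi(\lambda) = \int h(t) e^{it\lambda}\, dt$ with $h$ Schwartz, and let $u(t,\cdot) = e^{it|D|} \beta(|D|) f$. Then
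    \begin{equation}
        A_\nu f(x) = F_x(T\nu), \quad\text{where}\quad F_x(\mu) = \int h(t) u(Tt,x) e^{-it\mu}\, dt.
    \end{equation}
    The points $T\nu$ are $1$-separated, so $\sum_\nu |F_x(T\nu)|^2 \lesssim \| F_x \|_{H^1(\RR)}^2$. Plancherel's theorem and H\"older's inequality now give
    \begin{equation}
        Gf(x)^q \lesssim \int \langle t \rangle^2 |h(t)|^2 |u(Tt,x)|^q\, dt.
    \end{equation}
    By Theorem \ref{localSmoothing}, $\int_{|t| \leq 2^j} \| u(Tt,\cdot) \|_{L^q}^q\, dt \lesssim 2^j (2^j T)^\varepsilon \| f \|_{L^q}^q$ for $j \geq 0$. The rapid decay of $h$ lets us sum in $j$.
\end{proof}

\begin{lemma} \label{singleScaleLemma}
    Let $r$ be a power of two with $r \geq N$ and $r^2 \leq T$. Suppose $E$ has density at most $\delta$ at scale $r$, and let $X$ be the union of the $r^2$-cubes meeting $E$. Then for $2 \leq q \leq q_d$,
    \begin{equation} \label{singleScale}
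        \int_E |Af|^2 \lesssim T^\varepsilon \min \big( 1, L \delta^{\frac{2}{d+1}} \big)\, |X|^{2\theta(q)} \| f \|_{L^q}^2.
    \end{equation}
    When $q = 2$, the factor $|X|^{2\theta(q)}$ is omitted.
\end{lemma}
\begin{proof}
    Fix a Schwartz function $\phi$ with $|\phi| \geq 1$ on $[0,1]^d$ and with $\widehat{\phi}$ supported in $\{ |\xi| \leq 1/10 \}$. For an $r^2$-cube $Q \subset X$, let $\phi_Q$ be the corresponding translate and dilate of $\phi$. The Fourier transform of $\phi_Q A_\nu f$ is supported where $| |\xi| - \nu | \leq r^{-2}/5$. These annuli are disjoint, because $\Lambda$ is $1/N$-separated. Hence
    \begin{equation}
        \int_{E \cap Q} |Af|^2 \leq \| \phi_Q Af \|_{L^2}^2 \leq \sum\nolimits_\nu \| \phi_Q A_\nu f \|_{L^2}^2.
    \end{equation}
    On the other hand, Cauchy--Schwarz in $\nu$ and Lemma \ref{densityLemma} give
    \begin{equation}
        \int_{E \cap Q} |Af|^2 \leq L \sum\nolimits_\nu \int_{E \cap Q} |\phi_Q A_\nu f|^2 \lesssim T^\varepsilon L \delta^{\frac{2}{d+1}} \sum\nolimits_\nu \| \phi_Q A_\nu f \|_{L^2}^2.
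    \end{equation}
    Summing the smaller of the two bounds over $Q \subset X$, we get
    \begin{equation}
        \int_E |Af|^2 \lesssim T^\varepsilon \min \big( 1, L \delta^{\frac{2}{d+1}} \big) \int (Gf)^2 w, \quad\text{where}\quad w = \sum\nolimits_{Q \subset X} |\phi_Q|^2.
    \end{equation}
    Since $\| w \|_{L^\infty} \lesssim 1$ and $\| w \|_{L^1} \lesssim |X|$, H\"older's inequality bounds the last integral by a constant times $|X|^{2\theta(q)} \| Gf \|_{L^q}^2$. Now apply Lemma \ref{squareLemma}.
\end{proof}

\subsection{$L^q$ Estimates via a Choice of Scale}

Estimate \eqref{singleScale} is efficient when $|X|$ is not much larger than $|E|/\delta$. We decompose an arbitrary set into pieces for which this holds at some scale, together with a remainder of very low density.

\begin{prop} \label{weakTypeProp}
    Let $2 < q < q_d$, $\theta = \theta(q)$ and $\eta > 0$. Let $J$ be an integer with
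    \begin{equation} \label{JCondition}
        \eta J (1 - 2d\theta) \geq (d+1)/2.
    \end{equation}
    Let $r_0$ be the power of two in $[N,2N)$, let $r_{j+1} = r_j^2$, and take $T = r_{J+1}$. Then for every set $E$ of finite measure,
    \begin{equation} \label{weakType}
        \| Af \|_{L^2(E)} \lesssim_{\eta,J} N^{\eta} L^{\frac{d+1}{2} \theta} |E|^\theta \| f \|_{L^q}.
    \end{equation}
\end{prop}
\begin{proof}
    Let $\delta_j(x) = |E \cap Q| / |Q|$, where $Q$ is the $r_j$-cube containing $x$. After discarding a null set, we may assume that $\delta_j > 0$ on $E$ for all $j$. Let
    \begin{equation}
        E_* = \{ x \in E : \delta_J(x) \leq N^{-\eta J} \}.
    \end{equation}
    For $0 \leq j < J$ and dyadic $\delta \leq 1$, let
    \begin{equation}
        E_{j,\delta} = \{ x \in E : \delta/2 < \delta_j(x) \leq \delta\ \text{and}\ \delta_{j+1}(x) \geq N^{-\eta} \delta / 2 \}.
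    \end{equation}
    These sets cover $E$. Indeed, $\delta_0 \leq 1$, so a point $x \in E \smallsetminus E_*$ satisfies $\delta_{j+1}(x) \geq N^{-\eta} \delta_j(x)$ for some $j < J$.

    \emph{The sets $E_{j,\delta}$.} The set $E_{j,\delta}$ has density at most $\delta$ at scale $r_j$. The set $E$ occupies a fraction at least $N^{-\eta} \delta / 2$ of each $r_j^2$-cube which meets $E_{j,\delta}$. So the union of these cubes has measure at most $2 N^\eta |E| / \delta$, and Lemma \ref{singleScaleLemma} gives
    \begin{equation} \label{pieceBound}
        \int_{E_{j,\delta}} |Af|^2 \lesssim T^\varepsilon N^{\eta} \min \big( 1, L \delta^{\frac{2}{d+1}} \big)\, \delta^{-2\theta} |E|^{2\theta} \| f \|_{L^q}^2.
    \end{equation}
    Since $0 < 2\theta < 1/d < 2/(d+1)$, the right side decays geometrically as $\delta$ moves away from $L^{-(d+1)/2}$ in either direction. Summing in $\delta$ and $j$, we obtain
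    \begin{equation} \label{mainPart}
        \int_{E \smallsetminus E_*} |Af|^2 \lesssim J\, T^\varepsilon N^\eta L^{(d+1)\theta} |E|^{2\theta} \| f \|_{L^q}^2.
    \end{equation}

    \emph{The set $E_*$.} This set has density at most $N^{-\eta J}$ at scale $r_J$. Lemma \ref{singleScaleLemma}, with exponent $2$, gives
    \begin{equation} \label{starOne}
        \| Af \|_{L^2(E_*)} \lesssim T^\varepsilon L^{1/2} N^{-\frac{\eta J}{d+1}} \| f \|_{L^2}.
    \end{equation}
    Since $|Af| \leq L^{1/2} Gf$, H\"older's inequality and Lemma \ref{squareLemma} give
    \begin{equation} \label{starTwo}
        \| Af \|_{L^2(E_*)} \lesssim T^\varepsilon L^{1/2} |E|^{\frac{1}{2d}} \| f \|_{L^{q_d}}.
    \end{equation}
    Apply the Riesz--Thorin theorem, with weight $1 - 2d\theta$ on \eqref{starOne} and weight $2d\theta$ on \eqref{starTwo}. By \eqref{JCondition} and $L \leq 4N$,
    \begin{equation} \label{starPart}
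        \| Af \|_{L^2(E_*)} \lesssim T^\varepsilon L^{1/2} N^{-1/2} |E|^\theta \| f \|_{L^q} \lesssim T^\varepsilon |E|^\theta \| f \|_{L^q}.
    \end{equation}
    Finally, $T \leq (2N)^{2^{J+1}}$. Choosing $\varepsilon$ small in terms of $\eta$ and $J$, we have $T^\varepsilon \lesssim N^\eta$. Then \eqref{mainPart} and \eqref{starPart} give \eqref{weakType}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{extensionTheorem}]
    Choose exponents $2 < q_- < q < q_+ < q_d$. Let $\eta$ be the number $\varepsilon$ in \eqref{extensionBound}. Take $J$ large enough that \eqref{JCondition} holds for both $q_-$ and $q_+$, and define $m$ by \eqref{mDefinition} with $T = r_{J+1}$.

    For $f \in L^{q_\pm}$ and $\mu > 0$, the set $E = \{ |Af| > \mu \}$ has finite measure, since $A$ has a Schwartz kernel. Applying \eqref{weakType} to this set shows that $A$ is of weak type $(q_\pm,q_\pm)$, with constant $O \big( N^\eta L^{\frac{d+1}{2} \theta(q_\pm)} \big)$. As $\theta(q)$ is an affine function of $1/q$ for $q \geq 2$, the Marcinkiewicz interpolation theorem gives \eqref{extensionBound}.
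\end{proof}

\section{Analysis of Separated Spectra via Random Signs} \label{signsSection}

In this section $P$ satisfies the hypotheses of Theorem \ref{gapTheorem}. Let $\Sigma_R$ be the set of distinct eigenvalues of $P$ in $[R/2,4R]$, and let $\Pi_\lambda$ be the orthogonal projection onto the eigenspace of $\lambda$.

We use the standard short-time bound for the wave kernel under hypothesis (1). It is the pointwise estimate of \cite[Section 3]{Denson}, applied to point masses. Let $f_y$ be the kernel of $\psi(P/R)^2$, with its second variable frozen at $y$. There is $t_0 > 0$ such that for $|t| \leq 2t_0$ and all $K$,
\begin{equation} \label{waveKernel}
    |e^{itP} f_y(x)| \lesssim_K R^d \langle R\, d_M(x,y) \rangle^{-\frac{d-1}{2}} \max\nolimits_\pm \big\langle R (t \pm d^\pm(x,y)) \big\rangle^{-K}.
\end{equation}
Here $d_M$ is a Riemannian distance, and $d^\pm \sim d_M$ are the forward and backward Finsler distances determined by the principal symbol. For the degree operator and for $\sqrt{-\Delta}$, both are the geodesic distance.

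\begin{prop} \label{signProp}
    For $1 < p < 2$ and all large $R$, there are signs $a_\lambda = \pm 1$ such that
    \begin{equation}
        \Big\| \sum\nolimits_{\lambda \in \Sigma_R} a_\lambda \Pi_\lambda \Big\|_{L^p(M) \to L^p(M)} \gtrsim R^{d\theta}.
    \end{equation}
\end{prop}
\begin{proof}
    By Weyl's law, $\int_M \| f_y \|_{L^2}^2\, dy = \operatorname{Tr} \psi(P/R)^4 \sim R^d$. So we can choose $f = f_y$ with $\| f \|_{L^2}^2 \gtrsim R^d$. Setting $t = 0$ in \eqref{waveKernel} gives
    \begin{equation} \label{inputNorm}
        \| f \|_{L^p} \lesssim R^{d - d/p}.
    \end{equation}
    Let $g(x)^2 = \int_{t_0}^{2t_0} |e^{itP} f(x)|^2\, dt$. Unitarity gives $\int_M g^2 \gtrsim R^d$.

    We also have $g^2 \lesssim R^d$ pointwise. Indeed, if $d_M(x,y)$ is small compared with $t_0$, the right side of \eqref{waveKernel} decays rapidly in $R$ for $t_0 \leq t \leq 2t_0$. Otherwise its square is $O(R^{d+1})$ times a function of $t$ with integral $O(1/R)$. Consequently
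    \begin{equation}
        \int_M g^p \geq \| g \|_{L^\infty}^{p-2} \int_M g^2 \gtrsim R^{dp/2}.
    \end{equation}
    We have $e^{itP} f = \sum_{\lambda \in \Sigma_R} e^{it\lambda} \Pi_\lambda f$, and the frequencies $\lambda$ are separated. So Bessel's inequality for separated exponentials gives $g^2 \lesssim \sum_\lambda |\Pi_\lambda f|^2$. By Khintchine's inequality, some choice of signs satisfies
    \begin{equation}
        \Big\| \sum\nolimits_\lambda a_\lambda \Pi_\lambda f \Big\|_{L^p} \gtrsim \| g \|_{L^p} \gtrsim R^{d/2}.
    \end{equation}
    Comparing this with \eqref{inputNorm} proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gapTheorem}]
    The set $\Lambda = R^{-1} \Sigma_R$ lies in $[1/2,4]$, has $O(R)$ elements, and is $1/N$-separated for some $N \sim R$. Apply Theorem \ref{extensionTheorem} to the signs from Proposition \ref{signProp}. We obtain $m$ with $m(\lambda/R) = a_\lambda$ on $\Sigma_R$ and $\| m \|_{M^p} \lesssim R^{\frac{d+1}{2} \theta + \varepsilon}$.

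    The test function $f$ in the last proof has its spectrum in $\Sigma_R$, so $m(P/R) f = \sum_\lambda a_\lambda \Pi_\lambda f$. Therefore
    \begin{equation*}
        \K_p(P,R) \gtrsim R^{d\theta - \frac{d+1}{2} \theta - \varepsilon} = R^{\alpha/2 - \varepsilon}. \qedhere
    \end{equation*}
\end{proof}

On the sphere the test function $f$ is zonal, so transference fails there even for zonal inputs.

\section{Analysis of the Remaining Geometries via Wave Packets} \label{packetSection}

In this section $M$ is Riemannian, $P = \sqrt{-\Delta}$, and $0 < \theta < 1/2d$. We test transference on the operators
\begin{equation}
    W_h = \int h(t) e^{it(R - P)}\, dt.
\end{equation}

\begin{lemma} \label{windowLemma}
    Fix $h_0 \in C_c^\infty(\RR)$, and let $h = h_0(\cdot - \tau)$ with $0 \leq \tau \leq \log R$. Then
    \begin{equation}
        \| W_h \|_{L^p(M) \to L^p(M)} \lesssim R^\varepsilon \K_p(P,R) + 1.
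    \end{equation}
\end{lemma}
\begin{proof}
    Write $W_h = k(P)$, where $k(\lambda) = \int h(t) e^{it(R - \lambda)}\, dt$, and let $m(\lambda) = \psi(\lambda) k(R\lambda)$. Then
    \begin{equation}
        m(|D|/R) = \int h(t) e^{itR} e^{-it|D|} \psi(|D|/R)\, dt.
    \end{equation}
    H\"older's inequality in $t$ and Theorem \ref{localSmoothing} bound the $L^q$ norm of this operator by $O(R^\varepsilon)$. Thus $\| m \|_{M^p} \lesssim R^\varepsilon$. The difference $k(\lambda) - m(\lambda/R)$ is $O_K((R + \lambda)^{-K})$ for $\lambda \geq 0$ and every $K$, uniformly in $\tau$. So $W_h - m(P/R)$ has a uniformly bounded kernel.
\end{proof}

We describe the action of $W_h$ on a piece of an outgoing spherical wave. Let $\widetilde{M}$ be either $M$ or its universal cover. Take geodesic polar coordinates $(r,\omega)$ about a point $y \in \widetilde{M}$, with volume element $\Theta(r,\omega)\, dr\, d\omega$. For $b \in C_c^\infty(0,\infty)$ and $\varphi \in C^\infty(S^{d-1})$, set
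\begin{equation}
    a_t = \Theta^{-1/2}\, b(r - t)\, \varphi(\omega).
\end{equation}

\begin{lemma} \label{beamLemma}
    Let $h$ be supported in $[0,t_1]$. Suppose that for $0 \leq t \leq t_1$, the support of $a_t$ lies within the injectivity radius of $\widetilde{M}$ at $y$, and projects injectively to $M$. Let
    \begin{equation}
        B = \sup\nolimits_{0 \leq t \leq t_1} \big( \| \partial_t a_t \|_{L^2} + \| \partial_t^2 a_t \|_{L^2} + \| \Delta a_t \|_{L^2} \big).
    \end{equation}
    Then, after pushing functions forward to $M$, for $R \geq 1$ we have
    \begin{equation}
        \big\| W_h ( e^{iRr} a_0 ) - e^{iRr} \Theta^{-1/2} (h * b)(r)\, \varphi(\omega) \big\|_{L^2(M)} \lesssim \| h \|_{L^1} (1 + t_1) B / R.
    \end{equation}
\end{lemma}

This is a geometric optics calculation, given in the appendix. Since $p < 2$ and $M$ is compact, the same error bound holds in $L^p(M)$.

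\subsection{Constant Negative Curvature}

\begin{prop} \label{hyperbolicProp}
    If $M$ has constant curvature $-1$, then $\K_p(P,R) \geq R^c$ for some $c > 0$ and all large $R$.
\end{prop}
\begin{proof}
    We work on the universal cover, where $\Theta = \sinh^{d-1} r$. Fix $\ell > 0$ smaller than a tenth of the injectivity radius of $M$. Fix non-negative, non-zero bump functions $b$ and $h_0$, supported in $[1,1+\ell]$ and $[0,\ell]$ respectively. Let $\tau = \kappa \log R$, where $\kappa > 0$ is small, and let $h = h_0(\cdot - \tau)$. Let $\varphi$ be a standard bump function of height one on a cap of radius $\delta = e^{-2\tau}$.

    The supports of $a_t$, for $0 \leq t \leq \tau + \ell$, and of $g = \Theta^{-1/2} (h * b) \varphi$ have diameter at most $2\ell + O(e^{-\tau})$. So they project injectively to $M$. We have $B \lesssim \delta^{-2}$, and
    \begin{equation}
        \| a_0 \|_{L^p} \sim \delta^{\frac{d-1}{p}}, \qquad \| g \|_{L^p} \sim e^{\alpha \tau} \delta^{\frac{d-1}{p}}.
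    \end{equation}
    The error in Lemma \ref{beamLemma} is $O(\tau \delta^{-2}/R)$, which is $O(\delta^d)$ if $\kappa$ is small. Thus $\| W_h \|_{L^p \to L^p} \gtrsim R^{\kappa \alpha}$, and Lemma \ref{windowLemma} completes the proof.
\end{proof}

\subsection{Variable Curvature}

\begin{prop} \label{variableProp}
    Suppose that $d \geq 3$, that $M$ does not have constant sectional curvature, and that $\theta > 1/(2d+2)$. Then $\K_p(P,R) \geq R^c$ for some $c > 0$ and all large $R$.
\end{prop}
\begin{proof}
    Write $n = d - 1$.

    \emph{A degenerate family of Jacobi fields.} By Schur's lemma, there is a point at which the sectional curvature depends on the plane. At this point there is a unit vector $v$ whose Jacobi operator $H = \mathrm{Rm}(\cdot,v)v$ is not a scalar on $v^\perp$. Otherwise, orthogonal unit vectors would have the same scalar, and for $d \geq 3$ any two vectors have a common orthogonal vector. So we can choose an orthonormal basis $e_1,\dots,e_n$ of $v^\perp$ with $k_0 = \langle He_1, e_2 \rangle \neq 0$.

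    Let $\gamma$ be the geodesic with $\gamma'(0) = v$, and extend this basis by parallel transport. Define normal Jacobi fields along $\gamma$ by the initial data
    \begin{equation}
        (J_1,J_1') = (e_1,0), \qquad (J_2,J_2') = (0,e_1), \qquad (J_i,J_i') = (0,e_i)\ \ \text{for $i \geq 3$}.
    \end{equation}
    The Jacobi equation gives $J_1 = e_1 - \frac{s^2}{2} He_1 + O(s^3)$ and $J_2 = se_1 - \frac{s^3}{6} He_1 + O(s^4)$. Hence
    \begin{equation} \label{jacobiExpansion}
        J_2 - sJ_1 = \tfrac{s^3}{3} He_1 + O(s^4), \quad\text{and}\quad J_i = se_i + O(s^3)\ \ \text{for $i \geq 3$}.
    \end{equation}
    Let $\mathbf{J}(s)$ be the matrix with columns $J_1,\dots,J_n$. Then $\det \mathbf{J}(s) = \frac{k_0}{3} s^d + O(s^{d+1})$. Fix $\ell$, smaller than a tenth of the injectivity radius, such that $\mathbf{J}(s)$ is invertible for $0 < s \leq 3\ell$.

    Use Fermi coordinates $(s,x') \in \RR \times \RR^n$ about $\gamma$. For small $z \in \RR^n$, let $\gamma_z$ be the unit speed geodesic which starts at $(0,\mathbf{J}(0)z)$ in the direction of $(1,\mathbf{J}'(0)z)$. Its variation field at $z = 0$ is given by $\mathbf{J}$, so
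    \begin{equation} \label{geodesicExpansion}
        \gamma_z(s) = (s, \mathbf{J}(s) z) + O(|z|^2) \quad\text{for $-\ell \leq s \leq 5\ell$}.
    \end{equation}

    \emph{The wave packets.} For a small constant $\kappa > 0$, set
    \begin{equation}
        \rho = R^{-\kappa}, \qquad \sigma = \rho^4, \qquad \delta = \rho^7, \qquad Z = \delta \ZZ^n \cap [-\sigma,\sigma]^n.
    \end{equation}
    Then $\delta = \sigma \rho^3$, and the error in \eqref{geodesicExpansion} is $O(\delta)$ for $z \in Z$.

    Let $b(r) = b_0((r - \ell)/\rho)$, where $b_0 \geq 0$ is a fixed bump function supported in $[-1,1]$ with integral one. Fix a smooth $h \geq 0$, supported in $[0,4\ell]$ and equal to one on $[\ell/2,3\ell]$. For $z \in Z$, take polar coordinates on $M$ about $\gamma_z(-\ell)$. Let $\varphi_z \geq 0$ be a standard bump function, equal to one within angle $\delta$ of $\gamma_z'(-\ell)$ and supported within angle $2\delta$. Define
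    \begin{equation}
        f_z = e^{iRr} \Theta^{-1/2}\, b(r)\, \varphi_z(\omega), \qquad g_z = e^{iRr} \Theta^{-1/2} (h * b)(r)\, \varphi_z(\omega).
    \end{equation}
    Lemma \ref{beamLemma} applies with $B \lesssim \delta^{-2}$, and $\# Z \lesssim \delta^{-n}$. So
    \begin{equation} \label{packetError}
        \sum\nolimits_{z \in Z} \| W_h f_z - g_z \|_{L^p} \lesssim \delta^{-d-1} / R.
    \end{equation}

    \emph{The outputs are spread out.} We have $|g_z| \gtrsim \rho$ on the tube $F_z$ defined by $2\ell \leq r \leq 3\ell$ and $\varphi_z = 1$, which has measure $\sim \delta^n$. By \eqref{geodesicExpansion}, a point $(s,x') \in F_z$ satisfies $\ell/2 \leq s \leq 3\ell$ and $|x' - \mathbf{J}(s)z| \lesssim \delta$. As $\mathbf{J}(s)$ is uniformly invertible for these $s$, the tubes $F_z$ have bounded overlap. So their union has measure $\sim \sigma^n$. If $\kappa$ is small, the error \eqref{packetError} is negligible, and
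    \begin{equation} \label{outputBound}
        \Big\| \Big( \sum\nolimits_z |W_h f_z|^2 \Big)^{1/2} \Big\|_{L^p} \gtrsim \rho\, \sigma^{n/p}.
    \end{equation}

    \emph{The inputs are compressed.} All the $f_z$ are supported in the set $E$ of points $(s,x')$ such that $|s| \leq 2\rho$ and $x'$ lies within $O(\delta)$ of $\mathbf{J}(s) [-\sigma,\sigma]^n$. Write
    \begin{equation}
        \mathbf{J}(s) z = (z_1 + sz_2) J_1 + z_2 (J_2 - sJ_1) + \sum\nolimits_{i \geq 3} z_i J_i.
    \end{equation}
    By \eqref{jacobiExpansion}, for $|s| \leq 2\rho$ the set $\mathbf{J}(s)[-\sigma,\sigma]^n$ lies in a parallelepiped with one edge of length $O(\sigma)$, one of length $O(\sigma \rho^3)$, and $n - 2$ of length $O(\sigma \rho)$. Each of these bounds is at least $\delta$. So the $O(\delta)$-neighborhood of the parallelepiped has volume $O(\sigma^n \rho^d)$, and $|E| \lesssim \sigma^n \rho^{d+1}$.

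    Since $\sum_z \| f_z \|_{L^2}^2 \sim \rho \sigma^n$, H\"older's inequality gives
    \begin{equation} \label{inputBound}
        \Big\| \Big( \sum\nolimits_z |f_z|^2 \Big)^{1/2} \Big\|_{L^p} \lesssim |E|^\theta (\rho \sigma^n)^{1/2} \lesssim \rho^{\frac{1}{2} + (d+1)\theta} \sigma^{n/p}.
    \end{equation}
    By the Marcinkiewicz--Zygmund inequality, \eqref{outputBound} and \eqref{inputBound} imply that
    \begin{equation}
        \| W_h \|_{L^p(M) \to L^p(M)} \gtrsim \rho^{\frac{1}{2} - (d+1)\theta}.
    \end{equation}
    This is a positive power of $R$, and Lemma \ref{windowLemma} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidityTheorem}]
    A compact flat manifold is finitely covered by a flat torus, by Bieberbach's theorem. Lifting functions to the torus commutes with $m(P/R)$, and multiplies all $L^p$ norms by the same constant. So de Leeuw's theorem shows that (i) implies (ii). Clearly (ii) implies (iii).

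    It remains to prove the last sentence of the theorem, which also shows that (iii) implies (i). If $M$ does not have constant curvature, apply Proposition \ref{variableProp}. Otherwise we may assume the curvature is $\pm 1$, since rescaling the metric only rescales $R$. If the curvature is $-1$, apply Proposition \ref{hyperbolicProp}. If it is $+1$, then $M$ is a quotient of $S^d$, and the eigenvalues of $P$ are among the numbers $\sqrt{k(k+d-1)}$. These are $1$-separated, so Theorem \ref{gapTheorem} applies.
\end{proof}

\section{Upper Bounds on the Sphere via Local Smoothing} \label{upperSection}

Now let $P$ be the degree operator on $S^d$. Let $\TT = \RR / 2\pi\ZZ$, with normalized measure, and define
\begin{equation}
    Uf(t,x) = e^{itP} \beta(P/R) f(x) \quad\text{for $(t,x) \in \TT \times S^d$}.
\end{equation}
The following consequence of Theorem \ref{localSmoothing} is proved in the appendix.

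\begin{lemma} \label{sphereSmoothing}
    For $2 \leq q < \infty$, $R \geq 2$ and $1/R \leq \tau \leq \pi$,
    \begin{equation}
        \left( \fint_{|t| \leq \tau} \| Uf(t,\cdot) \|_{L^q(S^d)}^q\, dt \right)^{1/q} \lesssim R^\varepsilon (R\tau)^{s(q)} \| f \|_{L^q(S^d)}.
    \end{equation}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{sphereTheorem}]
    The lower bound in \eqref{sphereBounds} is a case of Theorem \ref{gapTheorem}. For the upper bounds, let $m \in C_c^\infty(1/4,8)$.

    Suppose first that $\theta > 1/2d$, so that $\alpha q > 1$ and $s(q) = \alpha - 1/q$. Summing Lemma \ref{sphereSmoothing} over dyadic $\tau$ gives
    \begin{equation} \label{weightedSmoothing}
        \big\| \langle Rt \rangle^{-\alpha} Uf \big\|_{L^q([-\pi,\pi] \times S^d)} \lesssim R^{\varepsilon - 1/q} \| f \|_{L^q}.
    \end{equation}
    As in \cite{Denson}, periodicity lets us write
    \begin{equation}
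        m(P/R) f = \int_{-\pi}^\pi b(t)\, Uf(t,\cdot)\, dt, \quad\text{where}\quad b(t) = \sum\nolimits_{j \in \ZZ} R\, \widehat{m}(R(t + 2\pi j)).
    \end{equation}
    For $|t| \leq \pi$ we have $\langle Rt \rangle^\alpha \lesssim \langle j \rangle^{-\alpha} \langle R(t + 2\pi j) \rangle^\alpha$, and the sequence $\langle j \rangle^{-\alpha}$ lies in $\ell^q$. So H\"older's inequality in $j$ gives
    \begin{equation} \label{periodized}
        \| \langle Rt \rangle^\alpha b \|_{L^p[-\pi,\pi]} \lesssim R^{1/q} C_p(m).
    \end{equation}
    By H\"older's inequality in $t$, together with \eqref{weightedSmoothing}, \eqref{periodized} and \eqref{GSInequality},
    \begin{equation}
        \| m(P/R) \|_{L^q \to L^q} \lesssim R^\varepsilon C_p(m) \lesssim R^\varepsilon \| m \|_{M^p}.
    \end{equation}
    This proves (a).

    Now suppose that $0 < \theta < 1/2d$. We have $m(P/R) = U^* \circ m(|D_t|/R) \circ U$, where the middle operator acts in the variable $t \in \TT$. We estimate the three factors on $L^p$.
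    \begin{itemize}
        \item The fixed-time estimate of Seeger, Sogge and Stein \cite{SSS} gives $\| U \|_{L^p \to L^p} \lesssim R^\alpha$.
        \item De Leeuw's restriction theorem, applied to the subgroup $R^{-1} \ZZ \times \{ 0 \}$ of $\RR^d$, bounds the norm of the middle factor by $\| m \|_{M^p}$.
        \item Lemma \ref{sphereSmoothing} gives $\| U^* \|_{L^p \to L^p} = \| U \|_{L^q \to L^q} \lesssim R^\varepsilon$.
    \end{itemize}
    Multiplying these bounds gives the upper bound in \eqref{sphereBounds}.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{beamLemma}]
    Let $v(t) = e^{iR(r-t)} a_t$. We have $|\nabla r| = 1$ and $\Delta r = \partial_r \Theta / \Theta$, so $2 \partial_r a_t + a_t \Delta r = -2 \partial_t a_t$. It follows that
    \begin{align}
        (P^2 - R^2) v &= e^{iR(r-t)} \big( 2iR\, \partial_t a_t - \Delta a_t \big), \label{helmholtz} \\
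        (\partial_t^2 + P^2) v &= e^{iR(r-t)} \big( \partial_t^2 a_t - \Delta a_t \big). \label{dalembert}
    \end{align}
    These identities are local, so they persist on $M$. Since $P + R \geq R$, \eqref{helmholtz} gives $\| (P - R) v \|_{L^2} \lesssim B$. Also $\| i \partial_t v - Rv \|_{L^2} \leq B$. Thus $w = (P + i\partial_t) v$ satisfies $\| w - 2Rv \|_{L^2} \lesssim B$.

    Next, $(\partial_t + iP) w = i (\partial_t^2 + P^2) v$. By \eqref{dalembert} and Duhamel's formula,
    \begin{equation}
        \| w(t) - e^{-itP} w(0) \|_{L^2} \leq tB.
    \end{equation}
    Therefore $\| v(t) - e^{-itP} v(0) \|_{L^2} \lesssim (1 + t) B / R$. Multiply by $h(t) e^{itR}$ and integrate in $t$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sphereSmoothing}]
    The operator $e^{i\pi P}$ is composition with the antipodal map, so we may assume $\tau \leq \pi/2$. Let $(\vartheta,\omega)$ be polar coordinates about a point of $S^d$. By rotation invariance, it suffices to estimate $Uf$ on the cap $\vartheta \leq \pi/4$.

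    Let $P_0 = P + (d-1)/2$, $g = \beta(P/R) f$, and $u = e^{itP_0} g$. Then $|u| = |Uf|$, and $u$ solves the conformal wave equation $\partial_t^2 u = \Delta u - \frac{(d-1)^2}{4} u$. The Penrose transform
    \begin{equation}
        (t',x') = \Omega^{-1} (\sin t,\ \omega \sin \vartheta), \quad\text{where}\quad \Omega = \cos t + \cos \vartheta,
    \end{equation}
    maps $\{ |t| + \vartheta < \pi \}$ conformally onto Minkowski space. The function $V(t',x') = \Omega^{(d-1)/2} u$ solves the Euclidean wave equation. The region $\{ |t| \leq \tau,\ \vartheta \leq \pi/4 \}$ is mapped into $\{ |t'| \leq 2\tau,\ |x'| \leq 1 \}$, and on it $\Omega$ and the Jacobian are comparable to one.

    The Cauchy data of $V$ are $\Omega^{(d-1)/2} g$ and $i \Omega^{(d+1)/2} P_0 g$, written in stereographic coordinates. By finite propagation speed, we may multiply them by a fixed cutoff equal to one on $\{ |x'| \leq 5 \}$. Call the resulting data $V_0$ and $V_1$. For every $j \geq 0$,
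    \begin{equation}
        \| V_0 \|_{W^{j,q}(\RR^d)} + \| V_1 \|_{W^{j-1,q}(\RR^d)} \lesssim_j \| g \|_{W^{j,q}(S^d)} \lesssim_j R^j \| f \|_{L^q}.
    \end{equation}
    So their Littlewood--Paley pieces at a dyadic frequency $\lambda \geq 1$ satisfy
    \begin{equation}
        \| V_{0,\lambda} \|_{L^q} + \lambda^{-1} \| V_{1,\lambda} \|_{L^q} \lesssim_j \min \big( 1, (R/\lambda)^j \big) \| f \|_{L^q}.
    \end{equation}
    Frequencies below one contribute $O(\| f \|_{L^q})$ at each time $|t'| \leq \pi$. Apply Theorem \ref{localSmoothing} to the other pieces. Taking $j$ large, we conclude by noting that
    \begin{equation*}
        \sum\nolimits_\lambda (1 + \lambda \tau)^{s(q) + \varepsilon} \min \big( 1, (R/\lambda)^j \big) \lesssim (\log R)\, (R\tau)^{s(q) + \varepsilon}. \qedhere
    \end{equation*}
\end{proof}

\end{document}
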